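\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\op}{\mathrm{op}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\BDD}{\mathrm{BDD}}
\newcommand{\Gap}{\mathrm{GapSVP}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cov}{cov}

\begin{document}

\title{Gaussian embeddings and the hardness of decoding random lattices}
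\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that removing Gaussian noise from a point of a Haar-random lattice is as hard as bounded distance decoding in the worst case. The reduction is classical, raises the dimension from $n$ to $n+1$, and loses a factor $O(\sqrt n)$ in the decoding radius. It applies to both search and decision. It also applies to Goldstein--Mayer lattices, where it shows that a random modular knapsack with $n+1$ weights is pseudorandom if $\Gap$ is hard in dimension $n$. Earlier classical polynomial-time reductions to decoding, with polynomial loss, needed dimension $\Omega(n^2/\log n)$ and did not reach the Haar measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preface}
This paper shows that a random lattice is essentially as hard to decode as any lattice. Here \emph{random} refers to the Haar measure $\mu$, the $\SL_m(\R)$-invariant probability measure on lattices of determinant one in $\R^m$ \cite{Sie}. To \emph{decode} is to recover a lattice point after Gaussian noise has been added to it.

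Random lattices achieve the capacity of the unconstrained Gaussian channel \cite{Pol,Loe}, but no efficient decoder for them is known at any inverse-polynomial noise level. They are also the standard model for the typical behavior of lattice algorithms, both in experiments \cite{NS,GN} and in recent rigorous analyses of sieving and dual attacks \cite{DL,Laa}. Ajtai \cite{Ajt02} derived the hardness of many problems on them from a conjectured $0$--$1$ law. One would like to derive it from a worst-case assumption instead.

Worst-case to average-case reductions have been known since \cite{Ajt96} for a different ensemble, the $q$-ary lattices. Their decoding problem is Learning with Errors (LWE). Regev \cite{Reg} reduced worst-case problems in dimension $n$ to LWE by a quantum algorithm. Peikert \cite{Pei} gave a classical reduction, which needs a modulus $q\ge 2^{n/2}$. For polynomial approximation factors, the resulting instances can be decoded only when the lattice has dimension $\Omega(n^2/\log n)$. The reductions of \cite{BLPRS,GINX} inherit this nearly quadratic loss, which is singled out as an open problem in \cite{BLPRS}. It can be traded against superpolynomial running time \cite{ABB}.

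For invariant measures, the closest results concern short vectors in lattices with algebraic structure. De Boer, Ducas, Pellet-Mary and Wesolowski \cite{BDPW} treat ideal lattices, and de Boer, Page, Toma and Wesolowski \cite{BPTW} treat module lattices of fixed rank. Both assume the Extended Riemann Hypothesis. In those works the dimension grows through the degree of the number field, so they do not cover unstructured lattices of large dimension. To our knowledge, no worst-case hardness theorem for decoding under $\mu$ was known, either classical or quantum.

We give a classical reduction which adds only one dimension. It rests on the fact that any lattice of rank $n$ can be mapped into a Haar-random lattice of rank $n+1$ by a Gaussian matrix, provided that the matrix is sampled first and the random lattice is built around its image.

\subsection{The two decoding problems}\label{subsec:problems}
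Throughout, $m=n+1$. Let $\rho_s(x)=e^{-\pi\|x\|^2/s^2}$, and let $\gamma_s$ be the Gaussian law of \emph{width} $s$, with density $s^{-d}\rho_s$ on $\R^d$.

A \emph{decoder} is a randomized map which takes a lattice $L\subset\R^m$ and a coset $y+L$, and either fails or returns a point of that coset. Its \emph{success probability at noise $\sigma$} is the probability that it returns $e$ on input $(L,e+L)$, where $L$ is random and $e\sim\gamma_\sigma$ is independent of $L$. With unlimited computation, decoding under $\mu$ is possible up to the Poltyrev limit $\sigma\approx0.607$ \cite{Pol}.

A \emph{test} takes the same input and accepts with some probability $\varphi(L,y+L)$. Its \emph{advantage at noise $\sigma$} is
\begin{equation}
\bigl|\E\,\varphi(L,e+L)-\E\,\varphi(L,U)\bigr|,
\end{equation}
where $U$ is uniform on $\R^m/L$. When these maps are used as oracles, they are handed a basis of $L$ and a representative $y$; see Section~\ref{sec:main} for the conventions.

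In the worst-case problem we are given a rational basis of a lattice $M\subset\R^n$ and a rational target $t$ close to $M$, and must find the closest point of $M$. The problem is called $\BDD_\alpha$ when $\dist(t,M)\le\alpha\la_1(M)$ is promised, where $\la_1(M)$ is the minimum distance. The length scale which arises in our proof is
\begin{equation}
\delta(M):=\min_{0\ne W\subset M}\det(W)^{1/\rk W},
\end{equation}
the minimum being over sublattices of all ranks. By Minkowski's theorem,
\begin{equation}\label{eq:delta}
\la_1(M)/\sqrt n\le\delta(M)\le\la_1(M).
\end{equation}

\subsection{Hardness for the Haar measure}

\begin{thm}\label{thm:haar}
There is an absolute constant $c>0$ with the following property. Let $0<\sigma\le1/2$ and $\beta\ge2^{-n/100}$. Suppose that, for Haar-random lattices in $\R^{n+1}$ at noise $\sigma$, we are given an oracle for a decoder with success probability at least $\beta$, or for a test with advantage at least $\beta$. Then a classical randomized algorithm finds the closest point of $M$ to $t$, for every lattice $M\subset\R^n$ and every $t$ with
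\begin{equation}\label{eq:radius}
\dist(t,M)\le c\,\sigma\,\delta(M).
\end{equation}
It succeeds with probability at least $1-2^{-n}$, in time polynomial in the input length and $1/\beta$.
\end{thm}

Recall that $\Gap_\gamma$ is the problem of approximating $\la_1(M)$ within a factor $\gamma$.

\begin{cor}\label{cor:gap}
With either oracle, one can solve $\BDD_{c\sigma/\sqrt n}$ and $\Gap_\gamma$ with $\gamma=O\bigl(n/(\sigma\sqrt{\log n})\bigr)$ on all lattices of rank $n$, in time polynomial in the input length and $1/\beta$.
\end{cor}

On a typical random lattice, noise of width $\sigma$ has length comparable to $\sigma\la_1(L)$. The corollary is therefore a self-reduction of bounded distance decoding with loss $O(\sqrt n)$. The running time does not grow with $1/\sigma$, so the statement has content for exponentially small noise too. For instance, a polynomial-time decoder for random lattices at noise $1.02^{-n}$ would solve $\BDD_\alpha$ on every lattice with $\alpha=c\,1.02^{-n}/\sqrt n$.

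\subsection{A finite ensemble}
For a prime $p$, put $h=p^{-1/m}$ and let $\mu_p$ be the law of
\begin{equation}\label{eq:La}
L_a:=h\cdot\{x\in\Z^m:\langle a,x\rangle\equiv0\pmod p\},
\end{equation}
where $a$ is uniform on $\F_p^m\setminus\{0\}$. Goldstein and Mayer \cite{GM} showed that $\mu_p\to\mu$ as $p\to\infty$, and this is how random lattices are usually generated in practice. Our reduction works for $\mu_p$ as well. This gives a statement in which the average-case instance is just a list of residues.

\begin{thm}\label{thm:knapsack}
Let $\sigma,\beta$ be as in Theorem~\ref{thm:haar}, and let $p\ge2^{n^4}$ be any prime. Let $a_1,\dots,a_{n+1}$ be independent and uniform modulo $p$. Let $x_1,\dots,x_{n+1}$ be independent Gaussians of width $\sigma p^{1/(n+1)}$, rounded to the nearest integer. Suppose an algorithm, given
\[
\Bigl(a_1,\dots,a_{n+1},\ \sum_i a_ix_i \bmod p\Bigr),
\]
recovers $x$ with probability at least $\beta$, or distinguishes this tuple from a uniform one with advantage at least $\beta$. Then the conclusions of Theorem~\ref{thm:haar} and Corollary~\ref{cor:gap} hold with this algorithm as the oracle, and with $p$ counted as part of the input.
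\end{thm}

\begin{rmk}
This knapsack is the dual form \cite{MM} of LWE with $n$ unknowns and $n+1$ samples. Its noise is about $\sigma p^{-n/(n+1)}$ times the modulus, and at that rate the theorems of \cite{Reg,Pei} give only approximation factors which LLL already achieves. On the other hand, our modulus is large. We do not remove the dimension loss for LWE with a \emph{polynomial} modulus, which is the form of the question in \cite{BLPRS}.
\end{rmk}

\subsection{The radius}
The reduction moves $t$ by a linear map in
\[
\Hom(M,L):=\{T\in\R^{m\times n}:TM\subset L\}.
\]
The next statement explains why $\delta(M)$ is the right scale for this, for each individual $M$.

\begin{prop}\label{prop:optimal}
Let $M\subset\R^n$ be any lattice and $L\sim\mu$. With probability at least $1-2^{-n}$, every injective $T\in\Hom(M,L)$ has $\|T\|_{\op}\ge\sqrt{m/2\pi}\,/\,(4\delta(M))$.
\end{prop}

Thus every embedding stretches some error of length $4\sigma\delta(M)$ to at least $\sigma\sqrt{m/2\pi}$, the typical length of the noise which the oracle handles.

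\subsection{Outline of the argument}
Suppose $L$ is random and $T$ is a discrete Gaussian element of the lattice $\Hom(M,L)$. If $t=v+e$ with $v\in M$, then $Tt\equiv Te$ modulo $L$. After a little more noise is added, this is a random instance whose noise level depends on $e$ only through $\|e\|$. The oracle can then be used to compare the distances of nearby targets to $v$, and so to walk toward $v$.

Sampling $T$ given $L$ would require short vectors of $L$. In Section~\ref{sec:construct}, after the background in Section~\ref{sec:prelim}, we sample $L$ given $T$ instead. Siegel's formula and Poisson summation show that the two orders of sampling agree up to the weight of the degenerate maps $T$. Section~\ref{sec:main} states a theorem covering both ensembles, and Section~\ref{sec:reduce} reduces it to a bound on that weight. Sorting degenerate maps by their kernel gives a sum over sublattices of $M$. We estimate this sum in Section~\ref{sec:sums} and prove the bound in Section~\ref{sec:degenerate}. Section~\ref{sec:deduce} derives the results stated above.

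Several ingredients come from earlier work. Pairing the target with Gaussian dual vectors, and smoothing the result with continuous noise, is the method of Regev \cite{Reg} and Peikert \cite{Pei}. They take the Gaussian wide enough that the matrix of coefficients is uniform modulo $q$. In our finite ensemble only the column span of that matrix has to be uniform, which allows a far narrower Gaussian. Locating a hidden center from acceptance probabilities is an idea of Peikert, Regev and Stephens-Davidowitz \cite{PRS}; we give a self-contained variant. Poisson summation over matrices is the device of Godement and Jacquet \cite{GJ}, and the sorting of integer matrices by kernel follows Katznelson \cite{Kat}.

\smallskip
\noindent\textbf{Conventions.} We assume that $n$ exceeds an absolute constant, since closest vectors can be found in polynomial time in bounded dimension. Logarithms are natural. Inside $\rho_s$ and $\gamma_s$, matrices carry the Frobenius norm. Distances between laws are total variation distances.

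\section{Preliminaries on lattices and Gaussians}\label{sec:prelim}

A sublattice $W\subset\La$ is \emph{primitive} if it is the intersection of $\La$ with a subspace. We then identify $\La/W$ with the projection of $\La$ orthogonally to $W$. One has $\det\La=\det W\cdot\det(\La/W)$ and $(\La/W)^*=\La^*\cap W^\perp$. If $\La$ has rank $k$, its successive minima satisfy Minkowski's inequality
\begin{equation}\label{eq:minkowski}
\la_1(\La)\cdots\la_k(\La)\le k^{k/2}\det\La.
\end{equation}
We write $\rho_s(S)=\sum_{x\in S}\rho_s(x)$ and $\eps_s(\La)=\rho_{1/s}(\La^*\setminus\{0\})$. The latter decreases in $s$. The following facts are standard \cite{Ban,MR}.

\begin{lemma}\label{lem:gauss}
Let $\La$ be a lattice of rank $k$ and let $s>0$.
\begin{enumerate}[label=(\roman*)]
\item We have $\rho_s(\La)=(1+\eps_s(\La))s^k/\det\La$, and $\rho_s(\La+y)\ge(1-\eps_s(\La))s^k/\det\La$ for $y$ in the span of $\La$. In particular, $\gamma_s$ modulo $\La$ is within $\eps_s(\La)$ of uniform.
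\item We have $\rho_{xs}(\La)\le x^k\rho_s(\La)$ for $x\ge1$, and $\rho_s(\La)\le\rho_s(W)\rho_s(\La/W)$ for primitive $W$.
\item The vectors longer than $Rs$ contribute at most $2^ke^{-2R^2}\rho_s(\La)$ to $\rho_s(\La)$.
\item If $k\le m$ and $s\ge n\la_k(\La)$, then $\eps_s(\La)\le e^{-n^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Poisson summation gives (i), and also $\rho_s(W+y)\le\rho_s(W)$. These imply (ii). For (iii), use $\rho_s(y)\le e^{-3\pi R^2/4}\rho_{2s}(y)$ for $\|y\|>Rs$, followed by (ii). By \cite[Lemma 3.3]{MR}, $\eps_s(\La)\le\eps$ whenever $\pi s^2\ge\la_k(\La)^2\log(2k(1+1/\eps))$, which gives (iv).
\end{proof}

\begin{prop}[Siegel's formula \cite{Sie,Rog}]\label{prop:siegel}
For $1\le k\le m-1$ and measurable $f\ge0$ on $\R^{m\times k}$,
\[
\int\sum_{X\in L^k,\ \rk X=k}f(X)\,d\mu(L)=\int_{\R^{m\times k}}f(X)\,dX.
\]
\end{prop}

Let $N\subset\R^k$ be a lattice with basis matrix $B$, where $k\le n$. The substitution $X=TB$ identifies $\Hom(N,L)$ with $L^k$, and $dX=\det(N)^m\,dT$. Hence $\Hom(N,L)$ has determinant $\det(N)^{-m}$, and
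\begin{equation}\label{eq:mean}
\int\sum_{\substack{T\in\Hom(N,L)\\ T\text{ injective}}}\rho_s(T)\,d\mu(L)=(s^k\det N)^m.
\end{equation}

A lattice $\La$ is \emph{stable} if $\delta(\La)=\det\La=1$. We write $\cov(\La)$ for the covering radius. It satisfies the elementary bounds $\la_{\rk\La}(\La)\le2\cov(\La)$ and $\cov(\La)^2\le\cov(W)^2+\cov(\La/W)^2$.

\begin{prop}[Canonical filtration \cite{Stu,Gra}]\label{prop:filtration}
Every lattice $W$ has a chain of primitive sublattices $0=W_0\subset\dots\subset W_\ell=W$ such that $W_i/W_{i-1}$ is $\theta_i$ times a stable lattice, where $\delta(W)=\theta_1<\dots<\theta_\ell$.
\end{prop}

\begin{prop}[\cite{RS,KL}]\label{prop:cover}
There is an absolute constant $C_0\ge1$ such that every stable lattice of rank $k$ has covering radius at most $C_0\sqrt k$.
\end{prop}

Regev and Stephens-Davidowitz \cite[Theorem 6.7]{RS} prove this with $C_0$ a multiple of the slicing constant, which is bounded by the theorem of Klartag and Lehec \cite{KL}. Corollary~\ref{cor:gap} can be proved without the last two propositions; see Remark~\ref{rmk:elementary}.

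\section{Constructing Gaussian embeddings}\label{sec:construct}

From now on, $\nu$ is either $\mu$ or $\mu_p$ for a prime $p\ge2^{n^4}$. Put $K=20e^{5\pi C_0^2}$.

\begin{defi}
A lattice $M=B\Z^n$ is \emph{tame} if it is given by a basis with $\|B\|_{\op},\|B^{-1}\|_{\op}\le4^n$. A width $s$ is \emph{admissible} for it if $K/\delta(M)\le s\le4^n$.
\end{defi}

A tame lattice has $4^{-n}\le\delta(M)\le4^n$, so admissible widths are at least $4^{-n}$. For tame $M$, set
\[
\Theta(L):=\rho_s(\Hom(M,L)),\qquad V:=(s^n\det M)^m.
\]
By Lemma~\ref{lem:gauss}(i), every $L$ of determinant one satisfies
\begin{equation}\label{eq:theta}
\Theta(L)=\bigl(1+\eps_s(\Hom(M,L))\bigr)V\ge V.
\end{equation}

\begin{defi}
The \emph{Gaussian embedding} of $M$ of width $s$ is the random pair $(L,T)$ obtained by drawing $L\sim\nu$, and then $T\in\Hom(M,L)$ with probability $\rho_s(T)/\Theta(L)$. We write $P$ for its law. For $\nu=\mu$, we call $T$ \emph{degenerate} if it is not injective. For $\nu=\mu_p$, we call $T$ degenerate if the integer matrix $h^{-1}TB$ has rank less than $n$ modulo $p$.
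\end{defi}

We approximate $P$ by the law $Q$ of a sampler which draws $T$ first. For $\nu=\mu$ it proceeds as follows.
\begin{enumerate}[label=(\Roman*)]
\item Draw $T\sim\gamma_s$ in $\R^{m\times n}$.
\item Draw an upper triangular $A\in\Z^{n\times n}$ with independent columns. Its diagonal entry $d_j\ge1$ has $\Pr(d_j=d)\propto d^{\,j-1-m}$, and the entries above $d_j$ are independent and uniform on $\{0,\dots,d_j-1\}$. Put $Y=TBA^{-1}$.
\item Let $g$ be the vector orthogonal to the columns of $Y$ with $\det(Y,g)=1$. Draw $\eta$ uniformly from $[0,1)^n$, and let $L=L_Y$ be the lattice with basis $(Y,\,g+Y\eta)$.
\end{enumerate}
Since $TB=YA$, we have $T\in\Hom(M,L)$.

For $\nu=\mu_p$, draw the $m$ rows of $T$ independently from $hM^*$, with probabilities proportional to $\rho_s$. If $T$ is degenerate, abort. Otherwise the congruence $a^{\mathsf T}(h^{-1}TB)\equiv0\pmod p$ has a nonzero solution $a$, unique up to scaling, and we take $L=L_a$.

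\begin{prop}\label{prop:density}
Let $M$ be tame and $s$ admissible. On nondegenerate pairs, $Q$ has density $\rho_s(T)/V'$ with respect to $\nu$ times counting measure on $\Hom(M,L)$, for a constant $V'\le(1+2^{-n})V$.
\end{prop}
\begin{proof}
Let $\nu=\mu$. Consider the pairs $(L,Y)$ in which $Y$ is an ordered basis of a primitive rank $n$ sublattice of $L$. The group $\SL_m(\R)$ acts on them transitively, with discrete stabilizers. One invariant measure on these pairs is $\mu$ times counting measure. Another is Lebesgue measure in $Y$ followed by step (III). Both are locally finite, so the first is a constant $c'$ times the second.

Every $X\in L^n$ of rank $n$ is uniquely $YA$, with $(L,Y)$ such a pair and $A$ in the Hermite normal form of step (II). For measurable $\Psi\ge0$ we therefore have
\begin{equation}\label{eq:unfold}
\begin{split}
\int\sum_{X\in L^n,\ \rk X=n}\Psi(L,X)\,d\mu(L)&=c'\sum_A\int\E\,\Psi(L_Y,YA)\,dY\\
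&=\sum_Ac'\det(A)^{-m}\int\E\,\Psi(L_{XA^{-1}},X)\,dX.
\end{split}
\end{equation}
Taking $\Psi$ to depend only on $X$, Proposition~\ref{prop:siegel} shows that the weights $c'\det(A)^{-m}$ sum to one. They are thus exactly the probabilities in step (II). Now put $X=TB$ and $\Psi=\psi(L,T)\rho_s(T)/V$. The right side of \eqref{eq:unfold} becomes $\int\psi\,dQ$, which proves the claim with $V'=V$.

Let $\nu=\mu_p$. Each lattice $L_a$ has probability $(p-1)/(p^m-1)\le p^{-n}$. So the density has the stated form, with $V'\le p^{-n}\rho_s(hM^*)^m$. Since $\la_n(hM^*)\le4^nh\le s/n$ and $h^{-m}=p$, parts (i) and (iv) of Lemma~\ref{lem:gauss} give
\begin{equation}\label{eq:grid}
\rho_s(hM^*)^m\le(1+e^{-n^2})^m\,p^nV\le(1+2^{-n})\,p^nV.
\end{equation}
This proves the claim.
\end{proof}

\begin{rmk}\label{rmk:efficient}
For tame $M$ and $16^{-n}\le s\le4^n$, both samplers run in polynomial time up to an error $O(2^{-n})$. In the first, outside an event of that probability, all $d_j$ are at most $4^n$ and the singular values of $T$ lie between $2^{-O(n)}$ and $2^{O(n)}$. The basis of $L$ and its inverse then have entries of size at most $2^{O(n^2)}$, and digits of the real variables are generated as they are needed. In the second, $s$ exceeds the lengths in the known basis of $hM^*$ by an exponential factor, so the discrete Gaussian sampler of \cite{GPV} applies.
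\end{rmk}

\section{The general theorem and comments}\label{sec:main}

An \emph{oracle} for a test $\varphi$ receives any basis of $L$ and any representative $y$. Using fresh randomness, it accepts with probability within $2^{-n}$ of $\varphi(L,y+L)$. Real inputs are supplied to whatever precision it requests, at a cost polynomial in the number of digits. An oracle for a decoder is defined likewise, and reports its answer through the integer coordinates of the lattice vector to be subtracted from $y$.

\begin{thm}\label{thm:general}
Let $\nu$ be $\mu$, or $\mu_p$ with $p\ge2^{n^4}$, and let $c=1/(16K)$. Let $0<\sigma\le1$ and $\beta\ge2^{-n/10}$. Suppose that the test $\varphi$ has advantage at least $\beta$ at noise $\sigma$ for $L\sim\nu$. There is a classical randomized algorithm which, given an oracle for $\varphi$, the parameters $\sigma,\beta$ (and $p$), and $M,t$ satisfying \eqref{eq:radius}, finds the closest point of $M$ to $t$. It succeeds with probability at least $1-2^{-n}$, in time polynomial in the input length and $1/\beta$.
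\end{thm}

The Haar measure is a measure on lattices and not on bases, which is why $\varphi$ is a function of $(L,y+L)$. An algorithm which expects a particular random description of its input also defines a test, provided that this description can be generated from any basis with a law depending only on $(L,y+L)$. The usual way to arrange this is to rebuild the basis from wide discrete Gaussian samples. For $\mu_p$ the issue does not arise, because $L_a$ determines $a$ up to a scalar.

We assume nothing about the behavior of $\varphi$ at noise levels other than $\sigma$. The algorithm queries it at many levels, and finds for itself one at which the acceptance probability is changing.

\section{Reducing Theorem~\ref{thm:general} to a bound on degenerate maps}\label{sec:reduce}

Let $\Theta^{\deg}(L)$ be the sum of $\rho_s(T)$ over degenerate $T\in\Hom(M,L)$. In this section we prove Theorem~\ref{thm:general} from the following estimate, whose proof is postponed to Section~\ref{sec:degenerate}.

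\begin{prop}\label{prop:degenerate}
If $M$ is tame, $s$ is admissible and $L\sim\nu$, then $\E\,\Theta^{\deg}(L)\le2^{-n}V$.
\end{prop}

\subsection{Generating random instances}

\begin{lemma}\label{lem:close}
If $M$ is tame and $s$ is admissible, then $P$ and $Q$ are within $2\cdot2^{-n}$ of each other, and $\E\,\eps_s(\Hom(M,L))\le2\cdot2^{-n}$ for $L\sim\nu$.
\end{lemma}
\begin{proof}
By \eqref{eq:theta}, the density of $P$ is at most $\rho_s(T)/V$. So degenerate pairs have $P$-probability at most $2^{-n}$, by Proposition~\ref{prop:degenerate}. On the other pairs $Q\ge P/(1+2^{-n})$, by Proposition~\ref{prop:density}. This gives the first claim. Since $Q$ has mass at most one, $\E[\Theta-\Theta^{\deg}]\le V'$. Hence $\E\,\Theta\le(1+2\cdot2^{-n})V$, and \eqref{eq:theta} gives the second claim.
\end{proof}

\begin{lemma}\label{lem:query}
Let $M$ be tame, and let both $s$ and $s/\sqrt2$ be admissible. Let $t=v+e$ with $v\in M$, and let $w\ge s\|e\|$. Draw $(L,T)\sim Q$ at width $s$, and independently $z\sim\gamma_w$. Then $(L,\,Tt+z+L)$ is within $6\cdot2^{-n}$ of $(L,\,e'+L)$, where $L\sim\nu$ and $e'$ is an independent Gaussian of width $\sqrt{w^2+s^2\|e\|^2}$.
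\end{lemma}
\begin{proof}
We may replace $Q$ by $P$ at a cost of $2\cdot2^{-n}$. Fix $L$, and put $H=\Hom(M,L)$ and $\eps=\eps_{s/\sqrt2}(H)\ge\eps_s(H)$. As in \cite{Reg}, add to $T$ an independent matrix $G\sim\gamma_s$. Completing the square and using Lemma~\ref{lem:gauss}(i), the density of $T+G$ at $X$ is
\[
\frac{\rho_{\sqrt2s}(X)\,\rho_{s/\sqrt2}(H-X/2)}{s^{mn}\rho_s(H)}\ \ge\ (1-2\eps)\,\frac{\rho_{\sqrt2s}(X)}{(\sqrt2s)^{mn}}.
\]
So $T+G$ is within $2\eps$ of $\gamma_{\sqrt2s}$. The mean of $2\eps$ over $L$ is at most $4\cdot2^{-n}$, by Lemma~\ref{lem:close} at width $s/\sqrt2$.

We may realize $z$ as $Ge+z'$, where $z'$ is an independent Gaussian of width $\sqrt{w^2-s^2\|e\|^2}$. Since $Tv\in L$, we have $Tt+z\equiv(T+G)e+z'$ modulo $L$. When $T+G$ is replaced by a sample from $\gamma_{\sqrt2s}$ independent of $L$, this vector has the law of $e'$.
\end{proof}

\subsection{Comparing distances}
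Assume in this subsection that $\sigma\ge2^{-n}$. Let $\Phi(w)=\E\,\varphi(L,e+L)$ for independent $L\sim\nu$ and $e\sim\gamma_w$. Put $\beta'=\beta/(5n)$.

\begin{lemma}\label{lem:scale}
For some integer $j\ge0$, the number $\sigma'=2^{j/2}\sigma$ satisfies $\sigma'<2$ and $|\Phi(\sigma')-\Phi(\sqrt2\sigma')|\ge\beta'$.
\end{lemma}
\begin{proof}
Under $\mu$ we have $\E\,\rho_2(L)=1+2^m$, by Proposition~\ref{prop:siegel}. Under $\mu_p$, a point of $h\Z^m\setminus hp\Z^m$ lies in $L$ with probability at most $1/p$. So
\[
\E\,\rho_2(L)\le\rho_2(hp\Z^m)+p^{-1}\rho_2(h\Z^m)\le2+2^m.
\]
In both cases Lemma~\ref{lem:gauss}(i) gives $\E\,\eps_2(L)\le2^{-n}$. Hence for $w\ge2$, the value $\Phi(w)$ is within $2^{-n}$ of the acceptance probability on uniform cosets, and $|\Phi(\sigma)-\Phi(w)|\ge\beta/2$. Starting from $\sigma$, at most $2n+2$ multiplications by $\sqrt2$ reach such a $w$. One of them changes $\Phi$ by at least $\beta'$.
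\end{proof}

The function $\Phi$ need not be monotone, so we build a monotone function from it. Fix $\sigma'$ as in Lemma~\ref{lem:scale}, and define
\begin{gather*}
F(x)=\Phi(\sigma'\sqrt x),\qquad f(x)=F(x)-F(x+1),\qquad\kappa=\frac{\beta'^3}{8m},\qquad D=\frac{m^2}{\kappa},\\
J(\xi)=\int_0^Dy\,f(y+\xi+\tfrac12)^2\,dy.
\end{gather*}

\begin{lemma}\label{lem:monotone}
For $0\le\xi<\xi'\le\frac12$ we have $J(\xi)-J(\xi')\ge\frac34\kappa\,(\xi'-\xi)$.
\end{lemma}
\begin{proof}
For $x\le x'$, the density of $\gamma_{\sigma'\sqrt{x'}}$ is at least $(x/x')^{m/2}$ times that of $\gamma_{\sigma'\sqrt x}$. Hence $|F(x')-F(x)|\le m(x'-x)/(2x)$. It follows that $|f(x)|\le m/(2x)$, and that $|f(x)-f(1)|\le m(x-1)$ for $x\ge1$. Since $|f(1)|\ge\beta'$, we get $|f|\ge\beta'/2$ on $[1,1+\beta'/(2m)]$, and so $\int_1^Df^2\ge\kappa$.

Write $J(\xi)-J(\xi')$ as the integral of $f(x)^2$ against a weight. The weight equals $\xi'-\xi$ on $[\xi'+\frac12,D+\xi+\frac12]$, an interval containing $[1,D]$. To the left of this interval it is nonnegative. To the right it is at least $-D$, and it vanishes after a further length $\xi'-\xi$. Therefore
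\[
J(\xi)-J(\xi')\ge(\xi'-\xi)\Bigl(\kappa-D\cdot\frac{m^2}{4D^2}\Bigr)=\tfrac34\kappa\,(\xi'-\xi).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:halve}
Let $M$ be tame and $t=v+e$, with $v\in M$ and $\|e\|\le r$. Suppose that $s=\sigma'/(4r)$ and $s/\sqrt2$ are admissible. Given $t,r,\sigma'$, one can compute a rational $t'$ with $\|t'-v\|\le r/2$. This takes time polynomial in the input length and $1/\beta$, and fails with probability $O(n^24^{-n})$.
\end{lemma}
\begin{proof}
Let $u_1,\dots,u_n$ be the standard basis of $\R^n$. Fix $i$ and $\tau\in[-r,r]$, and put
\[
\xi(\tau)=\frac{s^2\|e-\tau u_i\|^2}{\sigma'^2}=\frac{\|e\|^2-e_i^2+(\tau-e_i)^2}{16r^2}\le\frac14.
\]
We first estimate $J(\xi(\tau))$. For $x\ge\frac12$, apply Lemma~\ref{lem:query} to the target $t-\tau u_i$ with $w=\sigma'\sqrt x$. The oracle accepts the resulting query with probability $F(x+\xi(\tau))+O(2^{-n})$. Draw $y$ uniformly from $[0,D]$ and make four independent queries. Let $b_1,b_3\in\{0,1\}$ be answers at $x=y+\frac12$, and let $b_2,b_4$ be answers at $x=y+\frac32$. The variable
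\[
Dy\,(b_1-b_2)(b_3-b_4)
\]
is bounded by $D^2$ and has mean $J(\xi(\tau))+O(D^22^{-n})$. Since $\beta\ge2^{-n/10}$, we have $\kappa\ge2^{-0.3n}n^{-O(1)}$, so the bias is $o(\kappa/n)$. By Hoeffding's inequality, $(n/\beta)^{O(1)}$ repetitions determine $J(\xi(\tau))$ to within $\kappa/(200n)$, except with probability $4^{-n}$.

Do this for every multiple $\tau$ of $r/(4n)$ in $[-r,r]$, and let $\tau_i$ be the one with the largest estimate. Some such multiple $\tau^*$ has $|\tau^*-e_i|\le r/(8n)$. If $(\tau-e_i)^2>r^2/(4n)$, then $\xi(\tau)-\xi(\tau^*)\ge15/(1024n)$. Lemma~\ref{lem:monotone} then gives $J(\xi(\tau^*))-J(\xi(\tau))>\kappa/(100n)$, so $\tau$ is not chosen. Thus $(\tau_i-e_i)^2\le r^2/(4n)$ for each $i$, and we take $t'=t-\sum_i\tau_iu_i$.
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:general}, assuming Proposition~\ref{prop:degenerate}]
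Write $t=v+e$ with $v\in M$ and $\|e\|\le c\sigma\delta(M)$. By \eqref{eq:delta}, $v$ is the unique closest point. Compute an LLL-reduced basis $b_1,\dots,b_n$ \cite{LLL}, and rescale so that $1\le\|b_1\|<2$. Its Gram--Schmidt vectors satisfy $\|b_{i+1}^*\|^2\ge\|b_i^*\|^2/2$. If $\sigma<2^{-n}$, then $\|e\|<\frac12\min_i\|b_i^*\|$, and Babai's nearest plane algorithm \cite{Bab} finds $v$. So assume $\sigma\ge2^{-n}$.

We next make $M$ tame. Let $k$ be the last index with $\|b_k^*\|\le2$. As $\|e\|<1$, the nearest plane algorithm finds the coefficients of $b_{k+1},\dots,b_n$ in $v$. Subtract these terms from $t$ and project onto the span of $b_1,\dots,b_k$; this does not lengthen the error. For $i>k$, replace $b_i$ by a rational multiple of $b_i^*$ with length in $[2,4]$.

The new lattice is an orthogonal sum of a sublattice of $M$ and rank one lattices of determinant at least $2\ge\delta(M)$. Any sublattice $W$ of an orthogonal sum $M_1\oplus M_2$ has $\det W\ge\det(W\cap M_1)\det(\pi_2W)$, where $\pi_2$ is the projection onto $M_2$. So $\delta$ has not decreased, and \eqref{eq:radius} still holds. All Gram--Schmidt lengths now lie in $[2^{-n/2},2^{n/2+1}]$, and all Gram--Schmidt coefficients are at most $\frac12$ in absolute value. Hence $\|B\|_{\op}\le n2^{n/2+1}$ and $\|B^{-1}\|_{\op}\le n(3/2)^n2^{n/2}$, and the new lattice is tame. We call it $M$ from now on.

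Try every $\sigma'=2^{j/2}\sigma<2$ with $j\ge0$, and every power of two $r_0\in[4^{-n-1},4^n]$. For each choice, run the procedure of Lemma~\ref{lem:halve} with $r=r_0,r_0/2,\dots$ for as long as $r>4^{-n-1}$. Then round the coordinates of the final target in the basis $B$. This gives $O(n^2)$ lattice vectors, and we output the one closest to $t$.

It remains to show that $v$ is among them. Take $\sigma'$ from Lemma~\ref{lem:scale}, and the smallest $r_0$ in the list with $r_0\ge c\sigma\delta(M)$. If this run has any halving steps, then $r_0<2c\sigma\delta(M)$. At each step we then have
\[
\frac{2K}{\delta(M)}=\frac1{8c\,\delta(M)}\le\frac{\sigma'}{4r}\le4^n,
\]
so Lemma~\ref{lem:halve} applies. Except with probability $O(n^34^{-n})$, the final target is within $4^{-n-1}$ of $v$. Since $\|B^{-1}\|_{\op}\le4^n$, rounding returns $v$.
\end{proof}

\section{Sums over sublattices}\label{sec:sums}

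For a lattice $M$ of rank $n$, define
\[
Z_q(M,s):=\sum_W\bigl(s^{\rk W}\det W\bigr)^{-q},
\]
where $W$ runs over the nonzero primitive sublattices, including $M$ itself. The rank one terms already diverge at $q=n$. This is the reason for taking $m=n+1$.

\begin{lemma}\label{lem:zeta}
If $n+\frac12\le q\le m$ and $s\ge K/\delta(M)$, then $Z_q(M,s)\le4^{-n}$.
\end{lemma}
\begin{proof}
Rescale so that $\delta(M)=1$ and $s\ge K$. For $v\in M$, put $\omega(v)=\max\bigl(1,\|v\|/(2C_0\sqrt n)\bigr)$.

Let $W\subset M$ be primitive of rank $k$, with $W_i$ and $\theta_i$ as in Proposition~\ref{prop:filtration}. Then $\theta_i\ge\delta(W)\ge1$. By Proposition~\ref{prop:cover},
\[
\cov(W_i)^2\le\sum_{l\le i}\cov(W_l/W_{l-1})^2\le C_0^2n\,\theta_i^2.
\]
So $W_i$ contains $\rk W_i$ independent vectors with $\omega\le\theta_i$. Choosing vectors from $W_1,W_2,\dots$ in turn, we obtain independent $v_1,\dots,v_k\in W$ with
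\begin{equation}\label{eq:tuple}
\omega(v_1)\cdots\omega(v_k)\le\prod_i\theta_i^{\,\rk W_i-\rk W_{i-1}}=\det W.
\end{equation}
These vectors determine $W$. Hence the sum of $\det(W)^{-q}$ over primitive $W$ of rank $k$ is at most $S^k$, where $S=\sum_{v\in M}\omega(v)^{-q}$.

To bound $S$, let $\La$ be stable of rank $k$. Its Voronoi cell $\mathcal V$ is symmetric, has volume one, and lies in the ball of radius $C_0\sqrt k$. Pairing $y$ with $-y$ gives
\[
1=\sum_{v\in\La}\int_{\mathcal V}\rho_1(v+y)\,dy\ge\rho_1(\La)\int_{\mathcal V}\rho_1(y)\,dy\ge e^{-\pi C_0^2k}\rho_1(\La).
\]
Dilating a lattice by $\theta\ge1$ does not increase $\rho_1$. Applying Lemma~\ref{lem:gauss}(ii) along the canonical filtration of $M$, we get $\rho_x(M)\le x^ne^{\pi C_0^2n}$ for $x\ge1$. Consequently
\begin{equation}\label{eq:count}
\#\{v\in M:\omega(v)\le x\}\le e^{4\pi C_0^2n}\rho_x(M)\le e^{5\pi C_0^2n}x^n,
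\end{equation}
and
\[
S=q\int_1^\infty\#\{v:\omega(v)\le x\}\,x^{-q-1}\,dx\le\frac q{q-n}\,e^{5\pi C_0^2n}\le2m\,(K/20)^n.
\]
Thus $Ss^{-q}\le5^{-n}$, and $Z_q(M,s)\le\sum_{k\ge1}5^{-nk}\le4^{-n}$.
\end{proof}

\begin{rmk}\label{rmk:elementary}
With $\la_1(M)/\sqrt n$ in place of $\delta(M)$, the lemma is elementary. Rescale so that $\la_1(M)=\sqrt n$, and take $\omega(v)=\max(1,\|v\|/\sqrt n)$. Then \eqref{eq:minkowski} replaces \eqref{eq:tuple}, and the packing bound $(3x)^n$ replaces \eqref{eq:count}. The passage to a tame lattice does not decrease $\la_1$, so this version suffices for Corollary~\ref{cor:gap}.
\end{rmk}

\section{The weight of the degenerate maps}\label{sec:degenerate}

\begin{proof}[Proof of Proposition~\ref{prop:degenerate} for $\nu=\mu$]
In bases of $M$ and $L$, any $T\in\Hom(M,L)$ is an integer matrix. So the kernel of a degenerate $T$ is spanned by a nonzero primitive $W\subset M$. The maps with this kernel are the injective elements of $\Hom(M/W,L)$, with the same Frobenius norm. If $W$ has rank $j$, then by \eqref{eq:mean} their expected weight is
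\[
\bigl(s^{n-j}\det(M/W)\bigr)^m=V\,(s^j\det W)^{-m}.
\]
This also holds for $W=M$, where the only map is $T=0$. Summing over $W$ and using Lemma~\ref{lem:zeta}, we get $\E\,\Theta^{\deg}=V\,Z_m(M,s)\le4^{-n}V$.
\end{proof}

For $\mu_p$ the same sum is the main term. We must also control maps whose rank drops only modulo $p$, and kernels for which the grid $h\Z^m$ is too coarse to imitate Lebesgue measure.

\begin{proof}[Proof of Proposition~\ref{prop:degenerate} for $\nu=\mu_p$]
Put $R=\log p\ge n^4\log2$. For large $n$, and uniformly in such $p$,
\begin{equation}\label{eq:largep}
nm\log(nR)+3n^2<\frac R{2m}.
\end{equation}
Every $T\in\Hom(M,L_a)$ has its rows in $hM^*$. Conversely, let $T$ have its rows in $hM^*$, and let $k$ be the rank of $h^{-1}TB$ modulo $p$. Then
\begin{equation}\label{eq:prob}
\Pr\bigl(T\in\Hom(M,L_a)\bigr)=\frac{p^{m-k}-1}{p^m-1}\le p^{-k}.
\end{equation}

Call $T$ \emph{short} if all its rows have length at most $Rs$. By Lemma~\ref{lem:gauss}(iii) and \eqref{eq:grid}, the other matrices have total weight at most
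\begin{equation}\label{eq:long}
m\,2^ne^{-2R^2}\cdot2p^nV\le4^{-n}V.
\end{equation}
If $T$ is short, the rows of $h^{-1}TB$ have length at most $16^nRp^{1/m}$. By Hadamard's inequality and \eqref{eq:largep}, its minors have absolute value at most $(16^nR)^np^{1-1/m}<p$. Its rank modulo $p$ therefore equals its real rank.

A short degenerate $T$ thus has a kernel spanned by a primitive $W\subset M$ of rank $j\ge1$. Put $k=n-j$. The rows of $T$ lie in the rank $k$ lattice
\[
\La_W:=h\,(M^*\cap W^\perp),\qquad\det\La_W=h^k\det W/\det M.
\]
They span $W^\perp$, so $\la_k(\La_W)\le Rs$ if $k\ge1$. By \eqref{eq:prob}, the short maps with kernel $W$ have expected weight at most $p^{-k}\rho_s(\La_W)^m$. We compare this with
\begin{equation}\label{eq:mainterm}
p^{-k}\bigl(s^k/\det\La_W\bigr)^m=V\,(s^j\det W)^{-m}.
\end{equation}

Suppose first that $k=0$ or $\la_k(\La_W)\le s/n$. By parts (i) and (iv) of Lemma~\ref{lem:gauss}, the expected weight is at most twice \eqref{eq:mainterm}. These $W$ contribute at most $2VZ_m(M,s)\le2\cdot4^{-n}V$ in total.

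Suppose instead that $s/n<\la_k(\La_W)\le Rs$. Use $\rho_s\le\rho_{nRs}$, and apply the same two facts at width $nRs$. This bounds the expected weight by $2(nR)^{nm}$ times \eqref{eq:mainterm}. The extra factor is harmless because $\det W$ must be large. Indeed $\la_1(M^*)\ge4^{-n}$, so \eqref{eq:minkowski} gives
\[
\det\La_W\ge k^{-k/2}(4^{-n}h)^{k-1}\,s/n.
\]
Together with $\det M\ge4^{-n^2}$ and $s\ge4^{-n}$, this yields
\[
s^j\det W\ge h^{-1}\,16^{-n^2}n^{-n}\ge32^{-n^2}e^{R/m}.
\]
Splitting off a factor $(s^j\det W)^{-1/2}$, we see that these $W$ contribute at most
\[
2(nR)^{nm}\,32^{n^2/2}e^{-R/(2m)}\,V\,Z_{m-1/2}(M,s)\le2\cdot4^{-n}V,
\]
by \eqref{eq:largep} and Lemma~\ref{lem:zeta}. Adding the two cases and \eqref{eq:long}, we get $\E\,\Theta^{\deg}\le5\cdot4^{-n}V\le2^{-n}V$.
\end{proof}

\section{Deducing Theorems~\ref{thm:haar} and~\ref{thm:knapsack}}\label{sec:deduce}

\begin{lemma}\label{lem:search}
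Let $\sigma\le1/2$ and $\beta\ge2^{-n/100}$. A decoder for $\nu$ with success probability at least $\beta$ at noise $\sigma$ yields, with one call, a test with advantage at least $\beta/2$.
\end{lemma}
\begin{proof}
Put $\ell=\sqrt{m/2\pi}$. Let $\psi$ be the continuous function which equals $1$ on $[0,0.55\ell]$, equals $0$ beyond $0.56\ell$, and is linear in between. Reject if the decoder fails. If it returns $x$, accept with probability $\psi(\|x\|)$. Since $\psi$ is Lipschitz, polynomially many digits suffice for this.

For $e\sim\gamma_\sigma$, the chi-squared tail bound gives
\[
\Pr(\|e\|>0.55\ell)\le\bigl(1.21\exp(-0.21)\bigr)^{m/2}\le\exp(-m/104).
\]
A uniform coset meets the ball of radius $0.56\ell$ with probability at most the volume of that ball, which is at most $(0.56\exp(1/2))^m\le0.93^m$. The advantage is thus at least $\beta-\exp(-m/104)-0.93^m\ge\beta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:haar} and Corollary~\ref{cor:gap}]
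The theorem follows from Lemma~\ref{lem:search} and Theorem~\ref{thm:general} with $\nu=\mu$. By \eqref{eq:delta}, it solves $\BDD_\alpha$ for $\alpha=c\sigma/\sqrt n$. For any $\alpha<1/2$, there is a randomized polynomial-time reduction from $\Gap_\gamma$ to $\BDD_\alpha$ in the same dimension, with $\gamma=O(\alpha^{-1}\sqrt{n/\log n})$ \cite{Pei,LM}. This gives the corollary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knapsack}]
We turn the knapsack algorithm into a test or decoder for $\mu_p$. Given $(L,y+L)$, choose $a$ uniformly among the $p-1$ vectors with $L=L_a$. Write $y/h=x+y'$ with $x\in\Z^m$ and $y'\in[-\frac12,\frac12)^m$, and put $b=\langle a,x\rangle\bmod p$. By \eqref{eq:La}, both $b$ and $y'$ are unchanged when $y$ is moved within its coset. Run the algorithm on $(a,b)$.

If $L\sim\mu_p$, then $a$ is uniform and nonzero, hence within $p^{-m}$ of uniform. If $y\sim\gamma_\sigma$, then $x$ has the law in the theorem. If the coset is uniform, then $b$ is uniform and independent of $a$. So a distinguisher gives a test with advantage at least $\beta-2p^{-m}$. A search algorithm gives a decoder: if it outputs $x'$ with $\langle a,x'\rangle\equiv b$, we return $h(x'+y')$. The loss of $p^{-m}$ in success probability does not affect the last inequality in the proof of Lemma~\ref{lem:search}.

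Every query made in Section~\ref{sec:reduce} contains independent Gaussian noise of width greater than $h$. So polynomially many digits determine the rounding $x$, except with probability $2^{-n}$. This is absorbed in the error $O(2^{-n})$ in the proof of Lemma~\ref{lem:halve}. Theorem~\ref{thm:general} with $\nu=\mu_p$ now applies, and we conclude as in the previous proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:optimal}]
Let $W\subset M$ have rank $k$ and determinant $\delta(M)^k$, and put $s=1/(4\delta(M))$. By \eqref{eq:mean}, the injective maps in $\Hom(W,L)$ have expected total weight $4^{-km}$. If $T\in\Hom(M,L)$ is injective and $\|T\|_{\op}<s\sqrt{m/2\pi}$, then its restriction to the span of $W$ has weight at least $\exp(-km/2)$. By Markov's inequality, such a $T$ exists with probability at most $(\exp(1/2)/4)^{km}\le2^{-n}$.
\end{proof}

\end{document}
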